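\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[breaklinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\mi}{\mathrm{I}}
\newcommand{\cov}{\mathrm{Cov}}
\DeclareMathOperator{\avg}{avg}
\numberwithin{equation}{section}

\begin{document}
\title{Almost sure path localization for directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a directed polymer localizes around a favorite path for almost every environment. This holds in every dimension, throughout the strong disorder phase, for every environment with finite exponential moments. More precisely, for each $A$ there is $\delta>0$ such that the replica overlap at length $n$ falls below $\delta$ with probability at most $n^{-A}$.
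\end{abstract}
\maketitle

\section{Introduction and main result}
A directed polymer at low temperature is expected to follow a route selected by its environment. The known theorems to this effect hold with probability close to one for each large length. They leave open what happens in one fixed environment as the length grows. This paper answers that question. We first recall how localization is measured.

\subsection{Path localization}
Let $d\ge1$, and let $\cp_n$ be the set of nearest-neighbor paths $p=(p_1,\dots,p_n)$ in $\zz^d$ issued from the origin. Let $X$ be a random path with law $\mu$. For an interval $I\subseteq[1,n]$ of integers, put
\[
\ell_I(\mu,p):=\frac1{|I|}\sum_{t\in I}\mu(X_t=p_t).
\]
Following Chatterjee \cite{C}, the degree of localization and the overlap of $\mu$ are
\[
\ell(\mu):=\max_{p\in\cp_n}\ell_{[1,n]}(\mu,p),\qquad
\rho(\mu):=\sum_{p\in\cp_n}\mu(p)\,\ell_{[1,n]}(\mu,p).
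\]
They satisfy $\ell(\mu)^2\le\rho(\mu)\le\ell(\mu)$ \cite[Proposition 1.4]{C}. A deterministic sequence $(\mu_n)$ \emph{localizes} if $\liminf\ell(\mu_n)>0$. For random measures, the definition adopted in \cite{C} is that $1/\ell(\mu_n)$ be tight. We ask instead that the deterministic definition hold almost surely.

\subsection{Directed polymers in random environment}
Let $(\omega_{t,x})_{t\ge1,x\in\zz^d}$ be i.i.d.\ with a nondegenerate law $\nu$ such that
\begin{equation}\label{mom}
\lambda(\beta):=\log\ee e^{\beta\omega_{1,0}}<\infty\quad\text{for all }\beta\in\rr.
\end{equation}
The weight of $p\in\cp_n$ is $(2d)^{-n}\exp(\beta\sum_t\omega_{t,p_t})$. The sum of the weights is $Z_n$, and the normalized weights form the polymer measure $\mu_{\beta,n}$. The free energy is
\[
F(\beta):=\lim_n n^{-1}\ee\log Z_n=\sup_n n^{-1}\ee\log Z_n.
\]
There is $\beta_c\in[0,\infty]$ such that, for $\beta\ge0$, we have $F(\beta)<\lambda(\beta)$ exactly when $\beta>\beta_c$ \cite{CY}. Junk and Lacoin \cite{JL} showed that $\beta_c$ is also the boundary between weak and strong disorder. It is zero for $d\le2$ \cite{CV,L}, and it is finite if $\nu$ has no atom at the top of its support \cite{Co}.

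Localization of the endpoint for $\beta>\beta_c$ was established in \cite{CSY,V,BC1}. For the whole path, Chatterjee \cite[Theorem 1.5]{C} proved that
\begin{equation}\label{old}
\pp(\rho(\mu_{\beta,n})\le\delta)\le e^{C\beta}\sqrt\delta
\end{equation}
when $\beta$ is large and $\nu$ belongs to a class of bounded laws with smooth densities. He conjectured that this probability tends to zero for some fixed $\delta>0$ \cite[Conjecture 1.6]{C}. For Gaussian $\nu$, and under a hypothesis on $F'(\beta)$, Bates and Chatterjee \cite{BC2} showed that a typical path overlaps with an independent one. Bates \cite{B} extended this to all macroscopic time intervals.

The closest earlier result is that of Li, Sun, Wei and Zhang \cite{LSWZ}. They obtained these conclusions, and in particular
\begin{equation}\label{tight}
\lim_{\delta\to0}\limsup_{n\to\infty}\pp(\rho(\mu_{\beta,n})\le\delta)=0,
\end{equation}
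for general environments and all $\beta>\beta_c$. They also proved that $\ee\rho(\mu_{\beta,n})\to0$ when $F(\beta)=\lambda(\beta)$ \cite[Theorem 1.2(2)]{LSWZ}.

\subsection{Result}
\begin{thm}\label{main}
Assume \eqref{mom} and let $\beta>\beta_c$. For any $A>0$ and $\eta\in(0,1)$ there is $\delta>0$ such that for all large $n$, with probability at least $1-n^{-A}$,
\[
\mu_{\beta,n}\bigl\{p:\ \ell_I(\mu_{\beta,n},p)\ge\delta\text{ for every interval $I$ with }|I|\ge\eta n\bigr\}\ge1-\eta .
\]
\end{thm}

\begin{cor}\label{cor}
Assume \eqref{mom} and let $\beta>\beta_c$.
\begin{enumerate}[\upshape(a)]
\item For any $A>0$ there are $\delta_A>0$ and $C_A$ such that for all $n$ and $\delta$,
\[
\pp(\rho(\mu_{\beta,n})\le\delta_A)\le n^{-A},\qquad
\pp(\rho(\mu_{\beta,n})\le\delta)\le C_A\delta^A .
\]
\item There is a deterministic $\delta>0$ such that almost surely
\[
\liminf_{n\to\infty}\ell(\mu_{\beta,n})\ge\liminf_{n\to\infty}\rho(\mu_{\beta,n})\ge\delta .
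\]
\end{enumerate}
\end{cor}

Thus the exponent $1/2$ in \eqref{old} can be replaced by any number, and the conjecture of \cite{C} holds with any prescribed polynomial rate. The range of $\beta$ is optimal: for $\beta\le\beta_c$, both lower limits in (b) vanish almost surely, by the result of \cite{LSWZ} just quoted.

\subsection{Remarks and a question}
Our constants are not explicit in $\beta$, unlike the one in \eqref{old}, and \eqref{mom} is stronger than what \cite{LSWZ} need for \eqref{tight}. For a fixed $\delta$ one should not expect faster than polynomial decay in $n$. Heuristically, the overlap drops to $\delta$ when about $1/\delta$ disjoint routes have nearly equal weights, and such a coincidence should have polynomial probability. We do not prove a lower bound of this kind, and it would be interesting to find the true exponent as a function of $\delta$.

\section{Proof}
We absorb $\beta$ into $\omega$ and write $F=F(\beta)<\lambda=\lambda(\beta)$. \emph{Row $t$} is $(\omega_{t,x})_x$, and $\mf_t$ is generated by the first $t$ rows. We write $\mu=\mu_{\beta,n}$, with averages $\langle\cdot\rangle$, independent samples $X,X'$, and marginals $\theta_t=\mu(X_t=\cdot)$. Let $Z_{s,t}(x,y)$ be the total weight of the paths from $(s,x)$ to $(t,y)$, and let $|\cdot|$ be the $\ell^1$ norm.

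The positive constants $c,C$ may change from line to line and never depend on $n$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Terms $o(1)$ are deterministic, and $\avg_t$ is the average over the times at which the expression is defined.

The plan is as follows. A small overlap requires many essentially disjoint families of paths with comparable weights. In Section \ref{nearsec} we show that two such families cannot stay close to each other. In Section \ref{farsec} we show that $K$ distant families have comparable weights with probability at most $n^{C-cK}$. The input for this is a polynomial lower bound, proved in Section \ref{Dsec}, on
\[
D_m:=mF-\max_y\ee\log Z_{0,m}(0,y)\ \ge0 .
\]
Together these facts force independent paths to meet frequently. In Section \ref{endsec} we turn the meetings into overlap.

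\subsection{Preliminaries}
Let $Z$ be a positive combination of weights of paths, or of pairs of paths. A superscript $\circ$ means that a given row has been set to zero. The ratio $Z/Z^\circ$ is an average of terms $e^{\omega_{t,x}}$, or of products of two such terms. So Jensen's inequality gives
\begin{equation}\label{row}
\ee\bigl(e^{q|\log(Z/Z^\circ)|}\,\big|\,\text{other rows}\bigr)\le C_q\quad\text{for all }q>0 .
\end{equation}
The same argument gives the following \emph{one-row comparison}. Suppose that a row is set to zero, or resampled, or has some entries replaced by bounded numbers. Then the old and new Gibbs measures have mutual densities with bounded moments of all orders. For a set of paths determined by the other rows, the old and new probabilities are comparable after averaging over the row.

By \eqref{row} and the martingale decomposition, if $m$ rows are random and the others are fixed, then
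\begin{equation}\label{conc}
\ee e^{q(\log Z-\ee\log Z)}\le e^{Cq^2m}\quad\text{for }|q|\le1 .
\end{equation}
Let $Z^{(j)}$ be obtained by resampling the first $j$ of these rows. Then $\ee|\log(Z^{(j)}/Z^{(i)})|^4\le C(j-i)^2$, and dyadic chaining gives
\begin{equation}\label{max}
\ee\max_{j\le m}|\log(Z^{(j)}/Z)|^2\le Cm .
\end{equation}
As in \cite{CV}, for $0<q<1$ we have $\ee Z_{jm}^q\le(\sum_y\ee Z_{0,m}(0,y)^q)^j$. With \eqref{conc} this yields $qD_m\le d\log(2m+1)+Cq^2m$. Hence
\begin{equation}\label{rate}
D_m\le C\sqrt{m\log 2m},\qquad |\log Z_n-nF|\le n^{2/3}\ \text{ w.o.p.}
\end{equation}

Call a path $\gamma$ \emph{efficient} on $(t,t+L]$ if $\log Z_{t,t+L}(\gamma_t,\gamma_{t+L})\ge LF-L^{3/4}$.

\begin{lmm}\label{eff}
If $n^c\le L\le n^{1/4}$, then w.o.p.
\[
\avg_t\mu(X\text{ is not efficient on }(t,t+L])=o(1).
\]
\end{lmm}
\begin{proof}
Cut $[0,n]$ into $J\asymp n/L$ pieces along a grid of spacing $L$. There are at most $n^{CJ}$ choices for the positions at the ends of the pieces. So, outside $\mu$-probability $1/n$, the logarithms of the point-to-point partition functions along $X$ add up to at least $\log Z_n-CJ\log n$. By \eqref{conc}, w.o.p.\ none of them exceeds $F$ times its length by more than $L^{2/3}$. By \eqref{rate}, at most $CJL^{-1/12}$ pieces are then inefficient. Average over the $L$ grids.
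\end{proof}

For a probability $\pi$ on $\zz^d$, let $M_\delta(\pi):=\sum_x\pi(x)1_{\{\pi(x)<\delta\}}$. The next lemma is an analogue, for intermediate times, of the atomicity of the endpoint \cite{V,BC1}.

\begin{lmm}\label{atom}
For every $\eta>0$ there is $\delta>0$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item If $n$ is uniform in $(2N,3N]$, then $\ee M_\delta(\theta_t)\le\eta+o(1)$, uniformly in $t\le N$.
\item If $L=\lfloor n^{1/4}\rfloor$ and $\pi_t:=\mu(X_t=\cdot\,|\,X_{t-L},X_{t+L})$, then w.o.p.\ $\avg_t\langle M_\delta(\pi_t)\rangle\le\eta+o(1)$.
\end{enumerate}
\end{lmm}
\begin{proof}
Take a large even $m$. In an independent environment let
\[
W_x:=e^{-mF}Z_{0,m}(x,x),\qquad \Phi(\pi):=\ee\log\sum_x\pi(x)W_x .
\]
We have $\log\sum\pi(x)W_x\ge\sum\pi(x)\log W_x$. The right side is bounded in $L^2$ uniformly in $\pi$, and by reflection its mean is at least $-2D_{m/2}=-o(m)$.

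Now suppose that $M_\delta(\pi)>\eta/2$. The sum of $\pi(x)W_x$ over $\{\pi(x)<\delta\}$ has mean at least $c\eta m^{-d/2}e^{m(\lambda-F)}$. Its variance is at most $C_m\delta$, since $W$ has finite range. So $\Phi(\pi)\ge c_m:=m(\lambda-F)/2$ if $m$ is large and then $\delta$ is small. Altogether, for every $\pi$,
\begin{equation}\label{Phi}
\Phi(\pi)\ge c_m(M_\delta(\pi)-\eta).
\end{equation}

Insert $m$ fresh rows after time $t$, and keep only the paths that cross them with zero displacement. This gives $\ee\Phi(\theta_t)\le\ee\log Z_{n+m}-\ee\log Z_n-mF$. The average of the right side over $n$ is $o(1)$, which proves (a).

For (b), make such an insertion at each of $J\asymp n/L$ times $t_j$ spaced $2L$ apart, and call the new partition function $\hat Z$. Given all the $X_{t_j\pm L}$, the $X_{t_j}$ are independent with laws $\pi_{t_j}$. Jensen's inequality gives
\[
\sum_j\langle\Phi(\pi_{t_j})\rangle\le\ee(\log\hat Z\,|\,\omega)-\log Z_n-JmF .
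\]
By \eqref{conc} and \eqref{rate}, the right side is w.o.p.\ at most $3n^{2/3}=o(J)$. Use \eqref{Phi} and average over the offset of the grid.
\end{proof}

\subsection{Paths that stay close}\label{nearsec}
Let $\kappa:=1/(10(d+4))$. The following lemma says that following a prescribed trajectory is expensive. Its covariance estimate is in the spirit of Wehr and Aizenman \cite{WA}.

\begin{lmm}\label{pin}
Fix $\ep>0$. Given $y_1,\dots,y_L\in\zz^d$, let $W$ be the total weight of the paths $\gamma\in\cp_L$ such that $|\gamma_t-y_t|\le L^\kappa$ for at least $\ep L$ times $t$. Then $\log W\le LF-L^{4/5}$ with overwhelming probability in $L$, uniformly in $y$.
\end{lmm}
\begin{proof}
Let $w=\lceil L^\kappa\rceil$ and $T=\lfloor L^{1/5}\rfloor$, and let constants depend on $\ep$. Call $t$ a near time if $|\gamma_t-y_t|\le w$. Say that $\gamma$ is \emph{pinned} on $(s,s']$ if $s$, $s'$ and at least $\ep T/10$ times between them are near.

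A path counted in $W$ is pinned on at least $cLT$ intervals of length at most $T$. Classify these by their length and by $s$ modulo the length. We find a grid, with spacing in $[cT,T]$, such that $\gamma$ is pinned on at least $cL/T$ of its blocks. There are at most $T^2$ grids, so we may fix one.

Consider a block. Let $e^{V_j}$ be the total weight of the paths across it, of the parity reachable from the origin, that are pinned with respect to $y+4jwe_1$. The sequence $(V_j)_{j\in\zz}$ is stationary. Let $\theta^j_i$ be the probability of the site $i$ under the corresponding Gibbs measure. Let $U$ be the set of sites $(t,x)$ of the block with $|x-y_t|\le w$, and let $\chi$ be truncation at $\pm2w^3$.

Write $\cov(\chi(V_0-V_j),\omega_i)$ using an independent copy $\omega_i'$, and change $V_0$ first and $V_j$ second. The change in $V_0$ has the sign of $\omega_i'-\omega_i$, and has size at least $c\theta_i^0$ when $|\omega_i'-\omega_i|\ge c$. The change in $V_j$ contributes at most $C\ee\theta_i^j$. Summing over $i\in U$,
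\begin{align*}
cT\,\pp(|V_0-V_j|\le w^3)-C\sum_{i\in U}\ee\theta_i^j
&\le\cov\Bigl(\chi(V_0-V_j),\sum_{i\in U}\omega_i\Bigr)\\
&\le Cw^3\sqrt{Tw^d}.
\end{align*}
The translates of $U$ are disjoint, so $\sum_j\sum_{i\in U}\ee\theta_i^j\le T$ by stationarity. Since $w^{4+d/2}\le\sqrt T$, we get $\sum_{|j|\le w}\pp(|V_0-V_j|\le w^3)\le C$.

Call $j$ a peak if $V_j\ge\max_{|i-j|\le w}V_i-w^3$. The values at two peaks in $[1,w]$ differ by at most $w^3$, so the number of such peaks has second moment at most $Cw$. Therefore $0$ is a peak with probability $O(w^{-1/2})$. Blocks are independent, so w.o.p.\ this happens in only $o(L/T)$ of them.

Insert $10w^2$ fresh rows before and after each block, and call the new partition function $\hat Z$. W.o.p.\ all the variables involved are bounded by $\log L$. At a cost $e^{Cw^2\log L}$ per block, a path can either wait in the new rows, or travel to any of the translates with $|j|\le w$ and back. In a pinned block where $0$ is not a peak, the second option gains a factor $e^{w^3}$. Summing over the $2^{CL/T}$ possible sets of pinned blocks, our grid contributes at most
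\[
\hat Z\exp\bigl((Cw^2\log L-cw^3)L/T\bigr)
\]
to $W$. Finally, $\log\hat Z\le LF+Cw^2L/T$ w.o.p.\ by \eqref{rate}.
\end{proof}

Harris' inequality \cite{H} lets us take the polymer itself as the trajectory.

\begin{lmm}\label{near}
Let $L=\lfloor n^{1/4}\rfloor$ and fix $\ep>0$. Let $N_t$ be the event that $X$ and $X'$ do not meet in $(t,t+L]$, but are within distance $L^\kappa$ at $\ep L$ or more times in this interval. Then w.o.p.\ $\avg_t\mu^{\otimes2}(N_t)=o(1)$.
\end{lmm}
\begin{proof}
Fix $t$ and $\gamma\in\cp_n$. Consider the paths across $(t,t+L]$ that avoid $\gamma$ and are close to it in the above sense. Let $E_\gamma$ be the event that those from some starting point have total weight exceeding $\exp(LF-L^{4/5})$. By Lemma \ref{pin}, $\pp(E_\gamma)$ is negligible, uniformly in $\gamma$.

The event $E_\gamma$ depends only on the variables off $\gamma$ and is increasing in them, while $\mu(\gamma)$ is decreasing in them. So
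\[
\ee\sum_\gamma\mu(\gamma)1_{E_\gamma}\le\sum_\gamma\ee\mu(\gamma)\,\pp(E_\gamma),
\]
which is negligible. If $X=\gamma$ and $E_\gamma$ fails, the conditional probability that $N_t$ holds and $X'$ is efficient is at most $\exp(L^{3/4}-L^{4/5})$. Lemma \ref{eff} completes the proof.
\end{proof}

\subsection{The cost of fixing both ends}\label{Dsec}
The quantity $D_m$ is a nonrandom fluctuation. See \cite{ADH,N} for lower bounds on such quantities in first-passage percolation. We need the following estimate.

\begin{prop}\label{Dprop}
There is $c>0$ such that $\max_{\sqrt N\le m\le3N}D_m\ge N^c$ for all large $N$.
\end{prop}

Throughout this subsection we suppose, to the contrary, that the maximum is at most $N^{o(1)}$ along a sequence $N\to\infty$. Limits are taken along this sequence. Let $n$ be uniform in $(2N,3N]$ and $t$ uniform in $[1,N]$. The probability $\pp$ now includes these variables and the sample $X$, and every conditioning tacitly includes $n$ and the random times. Intervals are intersected with $[1,n]$.

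The cost for two paths to avoid each other on $I$ is
\[
G_I:=1-\log\mu^{\otimes2}(X_r\ne X_r'\text{ for all }r\in I)=1+2\log Z_n-\log Z_I^{(2)},
\]
where $Z_I^{(2)}$ is the weight of the pairs that do not meet in $I$. It is increasing in $I$, it obeys \eqref{row} and \eqref{max}, and $\ee G_I\le CN$. Put $g_b(t):=\min(G_{[t-b,t]},G_{[t,t+b]})$.

We will see that $G_I$ is nearly constant over a long range of scales. A noisy observation of it then biases the environment along the path in the same direction in every short block. This will contradict the fact that $X_t$ has entropy only $O(\log N)$. We start with the classical switching argument \cite{KM}.

\begin{lmm}\label{swap}
Fix a time $r$ and an interval on each side of $r$, or an interval on one side only. The intervals may have $r$ as an endpoint. Let $O$ be the part of the path from their far endpoints outward, and let $G$ be the smaller of their values $G_I$.
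\begin{enumerate}[\upshape(a)]
\item The total variation distance between the law of $(O,X_r)$ and the product of its marginals is at most the probability that $X$ and $X'$ fail to meet in one of the intervals. This also holds if $\mu$ is conditioned on positions contained in $O$.
\item If resampling row $r$ changes the law of $O$ by $\tau$ in total variation, then $\ee(\tau e^G\,|\,\text{other rows})\le C$.
\end{enumerate}
\end{lmm}
\begin{proof}
Exchange the pieces of $X$ and $X'$ that contain time $r$, cutting at the outermost meeting in each interval. This involution preserves $\mu^{\otimes2}$ and $O$, and it interchanges $X_r$ and $X_r'$. This proves (a).

Applied to $\mu^\circ$, the same involution shows that the laws of $O$ under $\mu$ and $\mu^\circ$ differ by at most $C\langle e^{\omega_{r,X_r}}1_E\rangle^\circ/\langle e^{\omega_{r,X_r}}\rangle^\circ$, where $E$ is the failure event. The conditional $L^2$ norm of this ratio is at most $Ce^{-G^\circ}$. Now (b) follows from \eqref{row}.
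\end{proof}

Let $K=\lfloor(\kappa/2)\log_2N\rfloor$, and let $I_k$ be the dyadic interval of length $2^k$ containing $t$. Let $\Lambda$ consist of $X_t$ and the numbers $\lfloor\log_2G_{I_k}\rfloor$, $k\le K$. We write $\mi$ for mutual information.

\begin{lmm}\label{scales}
There are $k\in[K/2,K]$ and $J\to\infty$ with $J=o(K)$ such that, with $a:=2^{k-J}$ and $G:=G_{I_k}$, the following hold.
\begin{enumerate}[\upshape(a)]
\item $\ee\log G=o(\log N)$, and $g_a(t)/G\to1$ in probability.
\item With probability $1-o(1)$, $g_b(t)\ge\frac12G(b/a)^{1/4}$ for all dyadic $b\le a$.
\item For at least half of the dyadic $u\in[2^{J/3}a,2^{2J/3}a]$, called \emph{admissible},
\[
\mi(\Lambda;\mf_{t+4u}|\mf_{t+u})+\mi(X_{t+2u};\omega|X_t,\mf_{t+4u})\le C .
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Let $y_t$ attain the maximum in $D_t$. For fixed $n$ and $t$ we have $-\ee\log\theta_t(y_t)\le D_t+D_{n-t}$. By Lemma \ref{pin} and \eqref{rate}, $\mu(|X_t-y_t|>n^\kappa)\to1$ in probability. Two paths at distance more than $n^\kappa$ cannot meet within $n^\kappa/2$ steps. So for $I=[t-2^{K+1},t+2^{K+1}]$,
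\[
G_I\le1-\log\theta_t(y_t)-\log\mu(|X_t-y_t|>n^\kappa).
\]
Our supposition gives $\log G_I/\log N\to0$ in probability, and also in mean because $\ee G_I\le CN$.

The increasing sequence $x_i:=\ee\log G_{[t,t+2^i]}$ therefore has $x_{K+1}=o(K)$. If $J\to\infty$ slowly, then $x_{k+1}-x_{k-J}=o(1)$ for all but $o(K)$ values of $k$. A shift of $t$ by $O(2^K)$ changes these means by $o(1)$. With probability $1-o(1)$ we have $[t-a,t+a]\subseteq I_k\subseteq[t-2^k,t+2^k]$, and (a) follows.

Next, consider those $i\le K$ for which $g_{2^j}(t)<2^{(j-i)/4}g_{2^i}(t)$ for some $j<i$. Covering them greedily from above by disjoint intervals $(j,i]$ shows that there are at most $C\log g_{2^K}(t)$ of them. The mean of this bound is $o(K)$. So (b) also holds for all but $o(K)$ values of $k$.

The integers in $\Lambda$ increase with $k$ and the last has mean $O(K)$, so $\Lambda$ has entropy $O(K)$. By the chain rule, the first term in (c) has sum $O(K)$ over dyadic $u\le2^K$. Given $X_{t+2u}$ and $\mf_{t+4u}$, the position $X_t$ is independent of $\omega$. So the second term equals
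\[
\mi(X_{t+2u};\omega|\mf_{t+4u})-\mi(X_t;\omega|\mf_{t+4u})=e(2u)-e(4u)+o(1),
\]
where $e(u):=\mi(X_t;\omega|\mf_{t+u})=O(K)$. Its sum is $O(K)$ too. By Markov's inequality, (c) holds for most $k$ if $C$ is large.
\end{proof}

Attach a \emph{label} $\sigma$ to each dyadic interval of length $2^k$. We use two choices. The first is $\sigma=1$. The second is $\sigma=Ge^{\mathcal N}$, where $\mathcal N$ is independent noise with density $5e^{-10|x|}$. For admissible $u$, let $V:=(X_t,X_{t+2u})$ and
\[
\Theta:=\frac{p(V,\sigma\,|\,\mf_{t+4u})}{p(X_t,\sigma\,|\,\mf_{t+u})},
\]
where $p$ denotes conditional densities evaluated at the realized values. For a time $s$, let $O_s$ be the path outside $(s-2a,s+2a)$, and let $Y:=(X_{s-2a},X_{s+2a})$.

\begin{lmm}\label{orth}
For either choice of label, the following hold.
\begin{enumerate}[\upshape(a)]
\item As $N\to\infty$, $\log\Theta$ is tight, uniformly over admissible $u$.
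\item For each $s$, let $\zeta_s$ be a random variable, bounded uniformly in $s$ and $N$. Let $\mb_s$ be a $\sigma$-algebra containing $O_s$, the label at $s$, and the rows outside $[s-a,s+a]$. Suppose that neither involves $t$. Then one can choose admissible $u$ so that, for $s$ uniform in $(t+u,t+2u]$ and every bounded $\psi$,
\[
\ee\,\cov(\zeta_s,\psi(\log\Theta)\,|\,\mb_s)=o(1).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
The logarithm of the ratio of a finer to a coarser conditional density is below $-x$ with probability at most $e^{-x}$. Its mean is a mutual information. So it is tight whenever this information is bounded. Now
\[
\Theta=\frac{p(X_t,\sigma|\mf_{t+4u})}{p(X_t,\sigma|\mf_{t+u})}\cdot p(X_{t+2u}|X_t,\sigma,\mf_{t+4u}).
\]
Since $\Lambda$ determines $G$ within a factor $2$, adding $\sigma$ to $\Lambda$ adds at most $10\log2$ to the first information in Lemma \ref{scales}(c). So the first factor has a tight logarithm. The second factor is at most $1$. Up to factors with tight logarithms, it is bounded below successively by
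\[
p(X_{t+2u}|X_t,\mf_{t+4u}),\qquad\mu(X_{t+2u}|X_t),\qquad\theta_{t+2u}(X_{t+2u}),
\]
where the middle step uses Lemma \ref{scales}(c). Lemma \ref{atom}(a) now gives (a).

For (b), let $\bar\zeta_s:=\zeta_s-\ee(\zeta_s|\mb_s)$ for $s\in[1,N]$, and zero otherwise. Let $A_u(t)$ be the average of $\bar\zeta$ over $(t+u,t+2u]$ minus its average over $(t+4u,t+5u]$. This is a convolution whose Fourier multiplier is at most $C\min(u|x|,1/(u|x|))$ on $[-\pi,\pi]$. Plancherel's identity gives $\sum_u\ee A_u(t)^2\le C$, the sum being over dyadic $u$. So $\ee A_u(t)^2\le C/J$ for some admissible $u$, and then $\ee(A_u(t)\psi(\log\Theta))=o(1)$.

For all but a fraction $o(1)$ of the pairs $(t,s)$ with $s\in(t+4u,t+5u]$, the variable $\Theta$ is $\mb_s$-measurable. These pairs contribute zero, and the claim follows.
\end{proof}

From now on $s$ is as in (b). Its law is uniform in $[1,N]$ up to $o(1)$. We may assume that $[s-2a,s+2a]\subset(t+u,t+2u)$ and $[t,t+4u]\subset I_k$. We take $\psi=\psi_B$ to be smooth, with $0\le\psi'\le1$, $\psi'=1$ on $[-B,B]$, and $\psi'$ of compact support.

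Fix $z_-<z_+$ in the support of the environment, and let $\Delta:=z_+-z_-$. Given a row $r$, a finite set $H$ and a small $\eta$, let $A^\pm$ be the event that $|\omega_{r,x}-z_\pm|\le\eta$ for all $x\in H$. Let $\nu^\pm$ be its probability under the product law.

\begin{lmm}\label{large}
$G\to\infty$ in probability.
\end{lmm}
\begin{proof}
Take $\sigma=1$. Fix a small $\eta$, and let $\circ$ refer to row $s$. Put
\[
H:=\{x:\mu^\circ(X_s=x|Y)\ge\delta\}.
\]
By Lemma \ref{atom}(a), the one-row comparison, and the first sentence of the last proof, we can choose $\delta$ so that $\ee\mu^\circ(X_s\notin H|Y)\le\eta+o(1)$. In this proof $c$ and $C$ do not depend on $\eta$ or $\delta$.

Let $\mb_s$ be generated by $O_s$ and all the variables except $(\omega_{s,x})_{x\in H}$. Let $h^\pm:=\pp(A^\pm|\mb_s)$. Since $h^+/\nu^+\asymp h^-/\nu^-$ and $|H|\le1/\delta$, the variable
\[
\zeta_s:=\frac{h^-}{\nu^-}\Bigl(\frac{1_{A^+}}{h^+}-\frac{1_{A^-}}{h^-}\Bigr)
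\]
is bounded. Let $\mu^\pm$ and $\Theta^\pm$ be computed with the variables on $H$ set to $z_\pm$. Put $\ee^-(\cdot):=\ee(\cdot\,1_{A^-}/\nu^-)$, which has total mass at most $C$.

Changing a row by at most $\eta$ changes $\log\Theta$ by at most $2\eta$, and $|\log(\Theta^+/\Theta^-)|\le\Delta$. So Lemma \ref{orth}, with $B$ large depending on $\eta$ and $\delta$, gives
\begin{equation}\label{notilt}
\ee^-\log(\Theta^+/\Theta^-)\le C\eta+o(1).
\end{equation}

We bound the left side from below. By Lemma \ref{scales}(a), the probability that two paths meet in $I_k$, but not in both $[s-a,s]$ and $[s,s+a]$, is at most $2\ee(e^{1-g_a(s)}-e^{1-G})=o(1)$. Also $\log\mu(V)$ is tight. So two independent paths with the same $V$ meet in both intervals with probability $1-o(1)$. By Lemma \ref{swap}(a), $Y$ and $X_s$ are asymptotically independent given $V$. Hence $\mu^+(Y|V)/\mu^-(Y|V)\to1$ in $\ee^-$-measure.

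Now $p(V|\mf_{t+4u})=p(V,Y|\mf_{t+4u})/\mu(Y|V)$, and $\mu(V|Y)$ does not involve row $s$. Jensen's inequality over the rows after $t+4u$ therefore gives
\[
\ee^-\log\frac{\Theta^+}{\Theta^-}\ge\ee^-\log\frac{\mu^+(Y)}{\mu^-(Y)}-C\eta-o(1).
\]
Moreover,
\begin{align*}
\log\frac{\mu^+(Y)}{\mu^-(Y)}
&=\log\frac{1+(e^\Delta-1)\mu^-(X_s\in H|Y)}{1+(e^\Delta-1)\mu^-(X_s'\in H)}\\
&\ge c\mu^-(X'_s\notin H)-C\mu^-(X_s\notin H|Y).
\end{align*}
Average over row $s$ and use \eqref{notilt}. We find that if $X,X'$ are drawn from $\mu^\circ$, then $X_s'\notin H$ with probability at most $C\eta+o(1)$.

Let $X''$ be obtained from $X$ by resampling the path in $(s-2a,s+2a)$. If $X_s'\in H$, then $X''_s=X'_s$ with conditional probability at least $\delta$. If in addition $X$ avoids $X'$ on $I_k$, then $X''$ and $X'$ meet in $I_k$, but only within distance $2a$ of $s$. Since $s$ is uniform, the latter event has probability at most $Ca/2^k+o(1)=o(1)$. Thus $\ee e^{-G}\le C\eta+o(1)$, and $\eta$ was arbitrary.
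\end{proof}

From here on $\sigma=Ge^{\mathcal N}$. Fix a small $\ep>0$, and call a quantity \emph{small} if it is $O(\ep^{4/5})+o(1)$. With i.i.d.\ uniform variables $U_r$, let
\[
S:=\{r\in[s-a,s+a]:U_r\le\ep\sigma^2/a\}.
\]
Let $\mu'$ be the polymer measure after the rows in $S$ are replaced by those of an independent copy $\tilde\omega$. Let $Y'$ be a sample of $Y$ from $\mu'$.

Write $\ee_S$ for integration of the rows $\omega_S$ under the product law. Let $\mg$ be generated by $\sigma$, the rows outside $S$, and the auxiliary variables $U$, $\tilde\omega$ and (below) $\delta$. Let $f(\omega)$ be the density of $\sigma$ given $\omega$. Given $\mg$, the density of $\omega_S$ with respect to the product law is $h_0:=f/\ee_Sf$.

\begin{lmm}\label{stab}
The following hold.
\begin{enumerate}[\upshape(a)]
\item $\ee\,\ee_S(h_0\log h_0)\le C\ep$.
\item The expected total variation distance between the laws of $O_s$ under $\mu$ and $\mu'$ is small.
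\item Let $r$ be uniform in $[s-a,s+a]$, and add it to $S$. Let $\tilde\theta_r$ be the law of $X_r$ when only row $r$ is replaced. Then $\ee\|\mu'(X_r=\cdot|Y')-\tilde\theta_r\|_1$ is small.
\end{enumerate}
\end{lmm}
\begin{proof}
For any one row, put $R=|G-G^\circ|$. Since $|\log(f/f^\circ)|\le10|\log(G/G^\circ)|$ and $G,G^\circ\ge1$,
\begin{equation}\label{fbd}
|\log(f/f^\circ)|\le10R,\qquad|f/f^\circ-1|\le Ce^{CR}/G^\circ .
\end{equation}
By \eqref{row}, the entropy of $f$ in that row is at most $Cf^\circ/(G^\circ)^2$. Each row belongs to $S$ with probability at most $\ep\sigma^2/a$, and $\int\sigma^2f^\circ\,d\sigma=C(G^\circ)^2$. Tensorization of entropy gives (a).

Relative entropy dominates $\ee_S(\sqrt{h_0}-1)^2$, and $h_0\le2+2(\sqrt{h_0}-1)^2$. So
\begin{equation}\label{transfer}
\ee\varphi\le2\ee\,\ee_S\varphi+C\ep\quad\text{whenever }0\le\varphi\le1 .
\end{equation}
The same holds with $S\setminus\{r\}$ in place of $S$.

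To prove (c), start from the environment with row $r$ replaced. Put $\tau_b:=\frac16\ep^{1/10}\sigma(b/a)^{1/4}$. We have $\pp(e^{\mathcal N}>\ep^{-1/10})\le\ep$. So by Lemmas \ref{scales} and \ref{large}, outside an event of small probability,
\begin{equation}\label{reg}
g_b(r)\ge2\tau_b\quad\text{for all dyadic }b\le a .
\end{equation}
Replace the other rows of $S$ in order of their distance from $r$. Let $m_b$ be the number of them within distance $2b$, so that $\ee(m_b|\sigma)\le4\ep\sigma^2b/a$.

We estimate under the product law. By \eqref{max}, the probability that $g_b(r)$ moves by more than $\tau_b$ in the first $m_b$ steps is at most $Cm_b/\tau_b^2$. By Lemma \ref{swap}(b), a row at distance at least $b$, replaced while $g_b(r)\ge\tau_b$, changes the law of $X_r$ by at most $Ce^{-\tau_b}\le C/\tau_b^2$ in mean. On \eqref{reg}, the total error is at most
\[
C\,\ee\sum_bm_b/\tau_b^2\le C\ep^{4/5}\sum_b(b/a)^{1/2}\le C\ep^{4/5}.
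\]
By \eqref{transfer} the error is small under the true law too. Outside the exceptional events, the final environment has $g_a(r)\ge\tau_a$, and $\tau_a\to\infty$ in probability. So conditioning on $Y'$ costs a further $o(1)$, by Lemma \ref{swap}(a). This proves (c).

Part (b) follows by the same argument at the single scale $b=a$, with the intervals $[s-2a,s-a]$ and $[s+a,s+2a]$.
\end{proof}

We now construct a local statistic that detects the bias. Fix a small $\eta$, and take $\delta_0$ such that Lemma \ref{atom}(a) holds with $2\delta_0$. Let $\delta$ be uniform in $[\delta_0,2\delta_0]$. For $r\in S$ and a value $y$ of $Y$, define $A_r^\pm$ and $\nu_r^\pm$ using the set
\[
H_r(y):=\{x:\mu'(X_r=x|Y=y)\ge\delta\}.
\]
If $\ep\sigma^2\le a$ and $|S|\le4\ep\sigma^2$, which has probability $1-o(1)$, put
\[
\xi(y):=\frac1{\sqrt\ep\,\sigma}\sum_{r\in S}\Bigl(\frac{1_{A_r^+}}{\nu_r^+}-\frac{1_{A_r^-}}{\nu_r^-}\Bigr).
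\]
Otherwise put $\xi(y):=0$. The sets $H_r(y)$ do not involve $\omega_S$. So under $\ee_S$, the variable $\xi(y)$ is centered and sub-Gaussian, with a constant depending only on $\eta$ and $\delta_0$. Let $\zeta(y)$ be obtained by truncating $\xi(y)$ at $\pm R$ and centering under $\ee_S$. Put $\zeta_s:=\zeta(Y)$.

\begin{lmm}\label{tilt}
One can choose $\eta$ and $R$ so that, for all sufficiently small $\ep$, $\liminf_N\ee\zeta_s\ge\Delta\sqrt\ep/4$.
\end{lmm}
\begin{proof}
Let $r$ be as in Lemma \ref{stab}(c). Let $f^\pm$ be the average of $f$ over the variables on $H_r(Y')$, conditioned on $A_r^\pm$. Since $r$ belongs to $S$ with probability $\ep\sigma^2/a$,
\[
\ee\xi(Y')=(2+a^{-1})\sqrt\ep\;\ee\Bigl(\sigma\,\frac{f^+-f^-}{f}\,1_E\Bigr),
\]
where $E$ is the event in the definition of $\xi$. By \eqref{fbd}, the integrand is bounded in $L^2$, uniformly in $\ep$.

By Lemma \ref{stab}(c) and the randomness of $\delta$, the set $H_r(Y')$ equals $H:=\{x:\tilde\theta_r(x)\ge\delta\}$ outside an event of small probability. So we may use $H$ instead, and drop $1_E$, at the cost of an error $O(\ep^{2/5})+o(1)$ in the last expectation. The set $H$ does not depend on $\sigma$, and $\int\sigma f\,d\sigma=G\,\ee e^{\mathcal N}$. The expectation thus becomes $\ee e^{\mathcal N}\,\ee(G^+-G^-)$, where $G^\pm$ are the corresponding averages of $G$.

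We have $\ee\tilde\theta_r(H^c)\le\eta+o(1)$. By the one-row comparison, passing from $A^-$ to $A^+$ raises $\log Z_n$ by at least $\Delta-C\sqrt\eta-o(1)$ in mean, with $C$ independent of $\eta$.

Next consider two paths conditioned not to meet in $I_k$, in the environment that defines $\tilde\theta_r$. By the Markov property at time $r$, both are in $H$ at that time with probability at most $\delta_0^{-2}e^{1+G-2g_a(r)}$. This tends to zero in probability by Lemmas \ref{scales}(a) and \ref{large}. By the one-row comparison again, $\log Z^{(2)}_{I_k}$ rises by at most $\Delta+C\eta+o(1)$ in mean. Therefore
\[
\ee(G^+-G^-)\ge\Delta-C\sqrt\eta-o(1).
\]
With $\eta$ small we get $\ee\xi(Y')\ge\Delta\sqrt\ep$, for small $\ep$ and large $N$.

The remainder $\chi=\xi(Y')-\zeta(Y')$ satisfies $\ee_Se^{q\chi}\le e^{q^2v_R}$ for $|q|\le1$, where $0<v_R\to0$ as $R\to\infty$. By Lemma \ref{stab}(a) and the entropy inequality, $\ee\chi\le C\ep/q+qv_R$. This is $C\sqrt{\ep v_R}$ for $q=\sqrt{\ep/v_R}$, and so is at most $\Delta\sqrt\ep/2$ if $R$ is large. Finally, replacing $Y'$ by $Y$ makes a small error, by Lemma \ref{stab}(b).
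\end{proof}

\begin{proof}[Proof of Proposition \ref{Dprop}]
Let $\mb_s$ be generated by $\mg$ and $O_s$, and take $u$ from Lemma \ref{orth}(b). Let $\mg_1\subseteq\mb_s$ be generated by $V$, $\sigma$, $U$, $\tilde\omega$, $\delta$ and the rows outside $S$ up to time $t+4u$. Let $h$ and $h_1$ be the densities of $\omega_S$ given $\mb_s$ and $\mg_1$. Then
\[
\Theta=\bar\Theta\,h_1(\omega_S),\quad\text{where }\bar\Theta:=\ee_S\Theta\text{ is $\mg_1$-measurable}.
\]

Lemma \ref{stab}(b) has two consequences. First, if $O_s$ were drawn from $\mu'$, we would have $h=h_0$. So $\ee\,\ee_S|h-h_0|$ is small. With Lemma \ref{stab}(a) and Jensen's inequality, it follows that
\[
e:=\ee_S(\sqrt h-1)^2+\ee_S(\sqrt{h_1}-1)^2
\]
has small mean. Second, drawing $Y$ from the $\mg_1$-measurable law $\mu'(\cdot|V)$ instead of $\mu(\cdot|V)$ makes a small error. So $\ee\,\ee_S(\zeta_sh_1)-\ee\zeta_s$ is small.

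For all $x>0$, the difference $\psi(\log\bar\Theta+\log x)-\psi(\log\bar\Theta)$ equals
\[
\psi'(\log\bar\Theta)(x-1)+O_B((\sqrt x-1)^2),
\]
and it is also $O_B(\min(1,|\sqrt x-1|))$. Since $\ee_S\zeta_s=0$ and $|\zeta_s|\le2R$, the Cauchy--Schwarz inequality gives
\[
\cov(\zeta_s,\psi(\log\Theta)|\mb_s)=\psi'(\log\bar\Theta)\,\ee_S(\zeta_sh_1)+O_{B,R}(e).
\]

It remains to remove $\psi'$. Up to a term of small mean, $|\ee_S(\zeta_sh_1)|$ is at most $2R\,\ee(\ee_S|h_0-1|\,|\,\mg_1)$. By Pinsker's inequality, this has $L^2$ norm at most $CR\sqrt\ep$. Also $\pp(|\log h_1(\omega_S)|>1)\le C\ee e$ is small. So Lemma \ref{tilt} gives
\begin{multline*}
\ee\,\cov(\zeta_s,\psi(\log\Theta)|\mb_s)\\
\ge\sqrt\ep\,\Bigl(\frac\Delta4-CR\,\pp(|\log\Theta|>B-1)^{1/2}\Bigr)-C_{B,R}\,\ep^{4/5}-o(1).
\end{multline*}
By Lemma \ref{orth}(a), we can choose $B$, independently of $\ep$, so that the bracket is at least $\Delta/8$ for large $N$. For small enough $\ep$, the right side then stays bounded away from zero. This contradicts Lemma \ref{orth}(b).
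\end{proof}

\subsection{Paths that stay apart}\label{farsec}
We return to a deterministic $n$, with $L=\lfloor n^{1/4}\rfloor$. Proposition \ref{Dprop} provides $m$ with $n^c\le m\le3L^{\kappa/10}$ and $D:=D_m\ge n^c$. Put $L_1:=m^5$, so that $dL_1\le L^\kappa$.

Given nonnegative numbers $b(x,y)$ supported on $|x|\le n$, let
\[
Z:=\sum_{x,y}b(x,y)Z_{0,L_1}(x,y).
\]
Call $Z$ \emph{good} if efficient paths carry at least half of it.

\begin{prop}\label{haz}
There is $c>0$ such that for every $A$, all large $n$, and all $b$ and $v\in\rr$,
\[
\pp(Z\text{ is good},\ v-\log^2n\le\log Z\le v)\le n^{-c}\,\pp(\log Z>v)+n^{-A}.
\]
\end{prop}

The first step of the proof combines Marton's coupling \cite{M} with random restrictions, as used for instance in \cite{EKLM}. The rest is a relative of Nazarov's bound for intersections of half-spaces (see \cite{KOS,K}), and uses a Bernoulli decomposition and a chain argument as in \cite{AGKW}.

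\begin{proof}
Let $\me$ be the event on the left. We may assume that $\pp(\me)\ge n^{-A}$. In this proof $\langle\cdot\rangle$ refers to the Gibbs measure of $Z$, and a path is identified with its set of sites. Choose $T=o(\log n)$, with $T\ge\log\log n$, such that $\pp(|\omega_{1,0}|>T)$ is negligible.

\emph{Step 1: the path is correlated with a predictable set.}
Cut the time interval into blocks of length $m$. Call a block \emph{high} for $\gamma$ if the point-to-point partition function between the positions of $\gamma$ at its ends is at least $e^{mF-D/2}$. Given efficient endpoints, the counting argument of Lemma \ref{eff} shows that some block is high with probability $1-o(1)$, because $mL_1^{-1/4}+C\log n\le D/2$.

Let $Q$ be the joint law of $(\omega,\gamma)$ conditioned on $\me$ and on the existence of a high block. Its density with respect to the unconditioned law is at most $3\cdot1_\me/\pp(\me)$. Let $\iota$ record the first high block and the two positions, so that $\iota$ takes at most $n^C$ values. Let $Z_\iota$ be the corresponding partition function. Given $(\omega,\iota)$, the path in that block has the Gibbs law of $Z_\iota$.

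Give the sites independent uniform marks $U_i$, and let $S_\tau:=\{i:U_i\le\tau\}$. For $i\in S_\tau$, let $q_{i,\tau}$ be the density of $\omega_i$ under $Q$, relative to its original law, given $\iota$, $U$ and the variables outside $S_\tau$. Put $\phi_{i,\tau}:=(1-1/q_{i,\tau})_+$.

Go through the sites in decreasing order of $U_i$. Keep $\omega_i$ with probability $1-\phi_{i,U_i}(\omega_i)$, and otherwise redraw it with density proportional to $(1-q_{i,U_i})_+$. Given $\iota$, the resulting environment $\omega'$ has the original product law. So $\ee_Q\log Z_\iota(\omega')\le mF-D$. By convexity of $\log Z_\iota$,
\begin{align*}
\frac D2\le\ee_Q\sum_{i\in\gamma}|\omega_i-\omega_i'|
&\le1+2T\,\ee_Q\sum_{i\in\gamma}\phi_{i,U_i}(\omega_i)\\
&=1+2T\int_0^1\ee_Q\sum_{i\in\gamma\cap S_\tau}\phi_{i,\tau}(\omega_i)\,\frac{d\tau}\tau .
\end{align*}
The range $\tau<1/n$ contributes at most $1$ to the integral. So there is a deterministic set $S$ whose associated functions satisfy
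\begin{equation}\label{corr0}
\ee_Q\sum_{i\in\gamma\cap S}\phi_i(\omega_i)\ge Dn^{-o(1)}.
\end{equation}

Outside an event of negligible $Q$-probability, the marginal density of $(\iota,\omega_{S^c})$ is at least $e^{-\log^2n}$. The conditional law of $\omega_S$ then has relative entropy at most $2\log^2n$. Since $\phi_i^2\le4(\sqrt{q_i}-1)^2$ and relative entropy is superadditive, the second moments of the $\phi_i$ under the original law add up to at most $8\log^2n$.

Take an independent copy $\tilde\omega$, and for $i\in S$ put
\[
v_i^\iota:=(\phi_i(\omega_i)+\phi_i(\tilde\omega_i))1_{\{c\le|\omega_i-\tilde\omega_i|\le2T\}} .
\]
Then \eqref{corr0} holds with $v^\iota_i$ in place of $\phi_i(\omega_i)$. By Bernstein's inequality and the bound on the density of $Q$, we have $\|v^\iota\|_2^2\le\log^3n$ outside an event of negligible $Q$-probability.

Let $\mathcal H$ be the family of the nonempty sets $\{i:v_i^\iota>2^{-j}\}$, over all values of $\iota$ and $0\le j\le\log_2n$. It has at most $n^C$ members. Define
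\[
\alpha(\gamma):=\max_{H\in\mathcal H}|\gamma\cap H|/\sqrt{|H|}.
\]
Decomposing $v^\iota$ into level sets gives $\sum_{i\in\gamma\cap S}v_i^\iota\le1+C\|v^\iota\|_2\,\alpha(\gamma)\log n$. Hence
\begin{equation}\label{corr}
\ee(1_\me\langle\alpha\rangle)\ge\pp(\me)Dn^{-o(1)}.
\end{equation}

Now condition on $\omega_{S^c}$ and on the unordered pairs $\{\omega_i,\tilde\omega_i\}$, $i\in S$. This fixes $\mathcal H$. Independent fair coins decide whether each $\omega_i$ takes the lower or the upper value of its pair.

\emph{Step 2: classes of paths.}
Let $N_\gamma(x)$ count the $H\in\mathcal H$ with $|\gamma\cap H|\ge x\sqrt{|H|}$. Put $K:=e^{10T}$, and choose $J\to\infty$ with $K^J=n^{o(1)}$.

Suppose that $\alpha(\gamma)\ge\sqrt D$ and $\alpha(\gamma)\in[2^i,2^{i+1})$. The numbers $N_\gamma(2^iK^{-j})$, $0\le j\le J$, lie between $1$ and $n^C$. So two consecutive ones have ratio at most $n^{C/J}$. These paths therefore fall into $n^{o(1)}$ classes $\mc$. Each class has parameters $x\ge D^{1/3}$ and $M\ge1$ such that, on $\mc$,
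\begin{equation}\label{class}
\alpha(\gamma)\le n^{o(1)}x,\qquad N_\gamma(x)\ge M,\qquad N_\gamma(x/K)\le n^{o(1)}M .
\end{equation}

Fix a class, and let $Z_\mc$ be its contribution to $Z$. Let $Z_H$ and $Z_H'$ be the contributions of its paths with $|\gamma\cap H|\ge x\sqrt{|H|}$ and with $|\gamma\cap H|<x\sqrt{|H|}/K$, respectively. Define
\begin{align*}
E_H&:=\{\log Z\le v,\ \log Z_H\ge v-2\log^2n\},\\
E_H'&:=\{\log Z>v,\ Z_H\ge Z_H'\}.
\end{align*}
We show in Step 3 that, up to a negligible error,
\begin{equation}\label{chain}
\pp(E_H)\le n^{o(1)}x^{-1}\pp(E_H').
\end{equation}

On $E_H'$ we have $1-Z_H'/Z_\mc\ge1/2$, and by \eqref{class} the sum of $1-Z_H'/Z_\mc$ over $H$ is at most $n^{o(1)}M$. Up to negligible errors, it follows that
\begin{align*}
\ee(1_\me\langle\alpha1_\mc\rangle)
&\le\frac{n^{o(1)}x}M\sum_H\ee\Bigl(1_\me\frac{Z_H}Z\Bigr)\le\frac{n^{o(1)}x}M\sum_H\pp(E_H)\\
&\le\frac{n^{o(1)}}M\sum_H\pp(E_H')\le n^{o(1)}\pp(\log Z>v).
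\end{align*}
Sum over the classes and remove the conditioning. The remaining paths contribute at most $\pp(\me)\sqrt D$. Comparison with \eqref{corr} gives $\pp(\me)\le n^{o(1)}D^{-1}\pp(\log Z>v)$, as required.

\emph{Step 3: proof of \eqref{chain}.}
Let $k=|H|$. We may assume that $k\ge x^2$, since otherwise $Z_H=0$. Generate the coins on $H$ from a uniformly random ordering of $H$ and an independent Binomial$(k,1/2)$ index $j$, giving the first $j$ sites their upper values. W.o.p.\ $|j-k/2|\le\sqrt k\log n$.

Put $u_0:=\lceil K\sqrt k/x\rceil$ and $u_1:=\lfloor\sqrt k/\log n\rfloor$. For $u\in[u_0,u_1]$ let $z:=ux/\sqrt k\ge K$. We claim that w.o.p., for all such $u$,
\begin{equation}\label{grow}
\begin{split}
Z_H(j+u)&\ge Z_H(j)\exp(e^{-3T}z),\\
Z_H'(j+u)&\le Z_H'(j)\exp(\log^2n+e^{-7T}z).
\end{split}
\end{equation}

For the first bound, sample $\gamma$ from the Gibbs measure of $Z_H(j)$. Given $\gamma$ and all other coins, a site of $\gamma\cap H$ has its lower value with probability at least $e^{-2T}/2$. By binomial and hypergeometric tail bounds, w.o.p.\ at least $ce^{-2T}z$ of the next $u$ sites lie on $\gamma$. By Markov's inequality, w.o.p.\ this holds for half of the Gibbs mass. Each of these sites rises by at least $c$, which gives the first bound.

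For the second, the weight of a path counted in $Z_H'$ is multiplied on average by at most $\exp(Ce^{2T}z/K)$. Markov's inequality gives the claim.

Now fix the ordering and the coins outside $H$. Call $j$ regular if $E_H$ and \eqref{grow} hold at $j$ and $|j-k/2|\le\sqrt k\log n$. Let $j_0$ be the least regular index. Since $e^{-3T}K\ge\log^7n$, the event $E_H'$ holds at $j_0+u$ for every $u\in[u_0,u_1]$. Since $Z$ increases with $j$, all regular indices lie in $[j_0,j_0+u_0)$. The binomial probabilities on $[j_0,j_0+u_1]$ are comparable. So the probability that $j$ is regular is at most $Cu_0/u_1\le n^{o(1)}/x$ times that of $E_H'$. This proves \eqref{chain}.
\end{proof}

Partition $\zz^d$ into cubes of side $L_1$, called \emph{cells}.

\begin{lmm}\label{far}
For every $A$ there is $K$ such that the following holds with probability at least $1-n^{-A}$ for large $n$. There are sets $\mathcal K_t$, each a union of at most $K$ cells, with $\avg_t\mu(X_t\notin\mathcal K_t)=o(1)$.
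\end{lmm}
\begin{proof}
Fix $t$ and condition on the rows outside $(t,t+L_1]$. For each cell $z$, the variable $Z^z:=Z_n\mu(X_t\in z)$ is of the form considered in Proposition \ref{haz}. Color the cells periodically with $4^d$ colors, so that the $Z^z$ of one color are independent.

Fix a color and an integer $v$. Let $\pi_z:=\pp(\log Z^z>v)$, and let $\Pi$ be the sum of the $\pi_z$ over this color. Consider the event that all these cells have $\log Z^z\le v$, while $k$ of them are good with $\log Z^z\ge v-\log^2n$. Apply Proposition \ref{haz} with $A=d+2$, taking $c\le1$. Summing over the choice of the $k$ cells, the probability of this event is at most
\[
\frac{(n^{-c}(\Pi+1))^k}{k!}\,e^{k-\Pi}\le e^{k+1}n^{-ck}.
\]

Take $k$ large and a union bound over $t$, the colors, and $|v|\le n^2$. We may then use $v=\lceil\log Z_n\rceil$. Let $\mathcal K_t$ be the union of the good cells with $\log Z^z\ge v-\log^2n$, of which there are at most $4^dk$. The cells below this level have negligible total mass. The cells that are not good have mass at most twice the probability that $X$ is inefficient on $(t,t+L_1]$. Lemma \ref{eff} completes the proof.
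\end{proof}

\subsection{From meetings to overlap}\label{endsec}
\begin{proof}[Proof of Theorem \ref{main}]
Every interval of length at least $\eta n$ contains one of $O(1/\eta)$ fixed intervals of length about $\eta n/3$. So it is enough to fix an interval $I$ with $|I|\ge cn$ and an arbitrary $\eta>0$, and to find $\delta>0$ such that $\mu(\ell_I(\mu,X)<\delta)\le\eta$ with probability at least $1-2n^{-A}$. We may remove from $I$ the times within $2L$ of $0$ or $n$.

Take $K$ from Lemma \ref{far} and put $\ep:=\eta/(100K^2)$. We fix an environment in which the conclusions of Lemmas \ref{atom}(b), \ref{near} and \ref{far} hold.

Choose $t$ uniformly in $I$, and then $r^-\in(t-L,t]$ and $r^+\in(t,t+L]$ uniformly and independently. Call this triple \emph{typical} for $X$ if the paths that occupy the same cells as $X$ at both times $r^\pm$ have $\mu$-mass at least $6\ep$. By Lemma \ref{far}, the triple is atypical with probability at most $6\ep K^2+o(1)\le\eta/10$. So, outside $\mu$-probability $\eta/5$, at least half of the triples are typical for $X$.

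Let $\varphi^-$ and $\varphi^+$ be the fractions of times in $(t-L,t]$ and $(t,t+L]$ at which $X'$ is within distance $L^\kappa$ of $X$. For $X$ as above, the mean of $\varphi^-\varphi^+$ over $t$ and $X'$ is at least $3\ep$. So both fractions are at least $\ep$ with probability at least $2\ep$. Define
\[
m_t(X):=\mu\bigl(X'\text{ meets }X\text{ in both }(t-L,t]\text{ and }(t,t+L]\bigr).
\]
By Lemma \ref{near},
\begin{equation}\label{meet}
\mu\bigl(\avg_{t\in I}m_t(X)<\ep\bigr)\le\eta/4 .
\end{equation}
By Lemma \ref{atom}(b) and Markov's inequality, a suitable deterministic $\delta>0$ gives
\begin{equation}\label{light}
\mu\bigl(\avg_{t\in I}M_\delta(\pi_t)>\ep/2\bigr)\le\eta/4 .
\end{equation}

Condition on $Y_t:=(X_{t-L},X_{t+L})$. The conditional mean of $\theta_t(X_t)$ is $\sum_x\pi_t(x)\theta_t(x)$, which is also the mean of $\pi_t(X_t')$. On the event in the definition of $m_t$, the exchange from Lemma \ref{swap} preserves $Y_t$ and interchanges $X_t$ and $X_t'$. So on that event $\pi_t(X_t')$ has the same law as $\pi_t(X_t)$. It follows that
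\[
\xi_t:=\theta_t(X_t)-\delta\bigl(m_t(X)-M_\delta(\pi_t)\bigr)
\]
has nonnegative mean given $Y_t$.

The variable $\xi_t$ is bounded and depends only on the path in $[t-L,t+L]$. For $t$ in one residue class modulo $2L$, the $\xi_t$ are therefore independent given all the $Y_t$. Chebyshev's inequality shows that the negative part of $\avg_{t\in I}\xi_t$ has $\mu$-mean $O(\sqrt{L/n})$. Together with \eqref{meet} and \eqref{light}, this gives
\[
\ell_I(\mu,X)=\avg_{t\in I}\theta_t(X_t)\ge\delta\ep/3
\]
outside $\mu$-probability $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} with $\eta=1/2$ gives the first bound in (a) for large $n$. The first step of the path alone shows that $\rho(\mu_{\beta,n})\ge1/(2dn)$. So the bound extends to all $n$ after decreasing $\delta_A$.

Let $\delta\le\delta_A$. Then $\pp(\rho(\mu_{\beta,n})\le\delta)$ is zero if $\delta<1/(2dn)$, and otherwise it is at most $n^{-A}\le(2d\delta)^A$. The case $\delta>\delta_A$ is covered by enlarging $C_A$. Part (b) follows from (a) with $A=2$ and the Borel--Cantelli lemma.
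\end{proof}

\end{document}
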